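# Comparing Wasserstein Barycenters of Collections of Distributions on Manifolds: Limit Laws and a Uniformly Valid Test

Claude

*Autonomous unpublished manuscript*

## Abstract

When every observation is a probability distribution, the natural notion of mean is the Wasserstein barycenter. This paper develops inference for unregularized barycenters on any closed Riemannian manifold. The only assumption is that an observation has a bounded density with positive probability. We show that sampling acts on the barycenter, to first order, as a random linear perturbation of the population objective. We deduce a central limit theorem in the 1-Wasserstein norm for almost every population, and show that "almost every" cannot be replaced by "every". We then construct a resampling test for equality of two barycenters. Its asymptotic level is controlled uniformly, including at the exceptional populations, and it detects differences down to the optimal order $N^{-1/2}$.

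## 1 Introduction

Many studies record one distribution per subject, such as a histogram of activity over the circle of daily times. Given two collections of such distributions, a basic question is whether their means agree. In transport geometry the mean is the Fréchet mean for the 2-Wasserstein distance, also called the barycenter. On the real line it is found by averaging quantile functions, and classical methods apply.

Rustamov and Majumdar (2023) studied this question on general domains and explained why they set the Fréchet mean aside. It can be non-unique, unstable and costly to compute. There was also no way to calibrate a test, since permutations address the wrong null hypothesis and no bootstrap was available. They compared centroids of a sliced Hilbert embedding instead, which tests a different hypothesis.

We solve the calibration problem for the barycenter itself on closed manifolds. The usual route to a limit law inverts the Hessian of the objective. Here that would require regularity for a coupled system of Monge–Ampère equations, which cannot be expected for histograms with jumps and empty bins. Our arguments never form a Hessian. They give three results.

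1. **Linearization (Theorem 4.1).** For every population, the empirical barycenter is within $o_P(N^{-1/2})$ of the minimizer of the population objective plus an explicit random linear term.
2. **Central limit theorem (Theorems 4.3 and 4.4).** After almost every reweighting of any population, the empirical barycenter is asymptotically Gaussian in the 1-Wasserstein norm. The population need not have finite support or belong to a parametric family.
3. **Two-sample test (Theorem 5.1).** An iterated bootstrap tests equality of barycenters with uniformly correct asymptotic level, whether or not a limit law exists.

## 2 Related Work

Barycenters were introduced by Agueh and Carlier (2011). Kim and Pass (2017) treated manifolds, and Le Gouic and Loubes (2017) proved consistency. The Fréchet analysis of variance of Dubey and Müller (2019) tests equality of means and variances jointly, so its null hypothesis is stronger than ours.

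**Limit laws.** Agueh and Carlier (2017) conjectured a central limit theorem for barycenters and proved it in special cases. The published results known to us concern the line (Panaretos and Zemel, 2016), Gaussian families (Kroshnin et al., 2021), or regularized barycenters (Carlier et al., 2021; Li et al., 2026). We treat the unregularized problem in every dimension. Our limit theorem concerns the measures themselves, and we make no claim about the $L^2$ fluctuations of transport maps that Agueh and Carlier considered.

**Stability.** Le Gouic et al. (2023) obtain parametric rates when the optimal maps are suitably bi-Lipschitz. Carlier, Delalande and Mérigot (2024) obtain the rate $N^{-1/30}$ in $\mathcal W_2$ from assumptions on the data alone. The preliminary estimates in Section 3.2 adapt two known tools. One is the control of transport plans by the Fenchel gap (Carlier et al., 2025; Mérigot, 2026; Ford, 2026). The other is the replace-one argument of Shalev-Shwartz et al. (2010).

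**Nonsmooth inference.** Linear perturbation of stochastic programs is classical in finite dimensions (King and Rockafellar, 1993). The ordinary bootstrap can fail where a parameter is not differentiable (Dümbgen, 1993; Fang and Santos, 2019). Our test borrows the maximization of $p$-values from Berger and Boos (1994), nested resampling from Beran (1988), and a small tolerance from Andrews and Shi (2013).

## 3 Preliminaries

### 3.1 Problem Setup

Let $\mathcal X$ be a smooth, closed, connected Riemannian manifold with dimension $n$, distance $d$, diameter $D$ and normalized volume $\mathrm{vol}$. A *meta-distribution* is a Borel probability measure $P$ on the compact space $\mathcal P(\mathcal X)$. We write $P\varphi=\int\varphi_\mu\,dP(\mu)$ and $\langle g,\nu\rangle=\int g\,d\nu$. Put
$$F_\mu(\nu)=\tfrac12\mathcal W_2^2(\mu,\nu),\qquad F_P=\int F_\mu\,dP(\mu),\qquad \mathcal E_P=F_P-\min F_P .$$
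The *barycenter* $b_P$ is a minimizer of $F_P$, chosen by a fixed Borel rule if there are several. Our goal is to test $H_0:b_P=b_Q$ from independent samples of $P$ and $Q$.

For a signed measure $h$ of total mass zero, let $\|h\|=\sup\{\langle g,h\rangle:\operatorname{Lip}g\le1\}$. Smooth $g$ suffice in this supremum, and $\|\nu-\nu'\|=\mathcal W_1(\nu,\nu')$. The completion under this norm is a separable Banach space $\mathcal F$.

Define $\kappa(\mu)=\max\{t\ge0:t\mu\le\mathrm{vol}\}\in[0,1]$ and $\kappa(P)=\int\kappa\,dP$. Our standing assumption is
$$\kappa(P)\ge k>0 .$$
It holds for some $k$ exactly when an observation has a bounded density with positive probability. Unless stated otherwise, constants $C$ depend only on $\mathcal X$ and $k$.

**Remark 3.1.** The assumption covers all histograms on fixed bins, viewed as piecewise constant densities. Convex bodies and flat cylinders are also covered, by placing them in a large flat torus. Distances inside the domain are unchanged. Mass outside it can be moved closer to every point of the domain, so barycenters are unchanged too.

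### 3.2 Potentials and Stability

Let $c=d^2/2$ and $\psi^c(x)=\min_y\{c(x,y)-\psi(y)\}$. Call $\psi$ *$\Lambda$-semiconcave* if $t\mapsto\psi(\exp_y tv)-\Lambda t^2|v|^2/2$ is always concave. Fix $\Lambda$ so that every $c(x,\cdot)$ has this property (Cordero-Erausquin et al., 2001).

Let $\Psi$ be the set of $D$-Lipschitz, $\Lambda$-semiconcave functions vanishing at a base point. It is convex and compact in $C(\mathcal X)$. Kantorovich duality gives
$$F_\mu(\nu)=\max_{\psi\in\Psi}\ \langle\psi,\nu\rangle+\langle\psi^c,\mu\rangle .$$
In particular, $F_\mu$ is $D$-Lipschitz for $\|\cdot\|$. A maximizer is called a *potential* for $(\mu,\nu)$.

**Proposition 3.2.** *There is $\gamma=\gamma(\mathcal X)>0$ with the following properties.*

*(a) If $\psi$ is a potential for $(\mu,\nu_0)$, then*
$$F_\mu(\nu)-F_\mu(\nu_0)-\langle\psi,\nu-\nu_0\rangle\ge\gamma\kappa(\mu)\|\nu-\nu_0\|^2 .$$

*(b) For $G\in C(\mathcal X)$, the functional $F_P+\langle G,\cdot\rangle$ has a unique minimizer $b_P[G]$. At any $\nu$ it exceeds its minimum by at least $\gamma k\|\nu-b_P[G]\|^2$.*

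*(c) For every meta-distribution $Q$, we have $\|b_Q-b_P\|\le C\|Q-P\|_{TV}$ and $\mathcal E_P(b_Q)\le C\|Q-P\|_{TV}^2$.*

**Proposition 3.3.** *There is a Borel map $\mu\mapsto\psi_\mu\in\Psi$ such that $\psi_\mu$ is a potential for $(\mu,b_P)$ for $P$-almost every $\mu$, and the function $P\psi$ attains its minimum at every point of $\operatorname{supp}b_P$.*

We fix one such map, which need not be unique. Setting $H_\mu(\nu)=F_\mu(\nu)-F_\mu(b_P)-\langle\psi_\mu,\nu-b_P\rangle$, we obtain
$$H_\mu\ge0\quad P\text{-a.e.},\qquad PH(\nu)\le\mathcal E_P(\nu). \tag{1}$$

To treat samples and resamples together, we use *weighted empirical measures*
$$S=\sum_i a_i\delta_{\mu_i},\qquad a_i\ge0,\quad\sum_ia_i=1,\quad\epsilon^2=\sum_ia_i^2 .$$
Here the $\mu_i$ are i.i.d. with law $P$ and the weights are deterministic. Random weights independent of the data are handled by conditioning.

**Proposition 3.4.** $\mathbb E\,\mathcal E_P(b_S)\le C\epsilon^2$ *and* $\mathbb E\|b_S-b_P\|^2\le C\epsilon^2$.

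## 4 Limit Laws for the Empirical Barycenter

### 4.1 Linearization

The function $(S-P)\psi=\sum_ia_i(\psi_{\mu_i}-P\psi)$ is a sum of independent centered random functions on $\mathcal X$. To first order, the sample affects the barycenter only through this function.

**Theorem 4.1.** *For every $\eta>0$,*
$$\Pr\Big\{\big\|b_S-b_P[(S-P)\psi]\big\|>\eta\epsilon\Big\}\longrightarrow0\qquad\text{as }\epsilon\to0,$$
*uniformly over the weights, over all $P$ with $\kappa(P)\ge k$, and over the choice of potentials.*

### 4.2 Central Limit Theorem

The map $G\mapsto b_P[G]$ can remain nonlinear at small scales. The next definition excludes this.

**Definition 4.2.** $P$ is *regular* if there is a bounded linear map $L:L^1(P)\to\mathcal F$ with $L1=0$ such that, for every bounded Borel $f$ with $Pf=0$,
$$\|b_{(1+tf)P}-b_P-tLf\|=o(t)\qquad(t\to0).$$

There is no Lebesgue measure on the space of populations, so we express genericity through random reweighting. For $f\in C(\mathcal P(\mathcal X))$, let $P^f=e^fP/P(e^f)$.

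**Theorem 4.3.** *Let $\kappa(P)>0$, and let $\Pi$ be any Gaussian measure with full support on $C(\mathcal P(\mathcal X))$. Then $P^f$ is regular for $\Pi$-almost every $f$.*

The reweighting may be arbitrarily small. If $P$ has finite support, the theorem says that Lebesgue-almost every vector of weights is regular.

**Theorem 4.4.** *Let $P$ be regular, and let $P_N$ be the empirical measure of $N$ observations. Then*
$$\sqrt N\,(b_{P_N}-b_P)\rightsquigarrow Z_P\quad\text{in }\mathcal F,$$
*where $Z_P$ is a centered Gaussian vector. In particular, $\sqrt N\,\mathcal W_1(b_{P_N},b_P)\rightsquigarrow\|Z_P\|$. For every Lipschitz $g$,*
$$\sqrt N\,\langle g,b_{P_N}-b_P\rangle=\frac1{\sqrt N}\sum_{i=1}^NI_g(\mu_i)+o_P(1),$$
*where $I_g$ is defined by $P(fI_g)=\langle g,Lf\rangle$ and satisfies $|I_g|\le C\operatorname{Lip}g$.*

Exceptional populations exist even on the circle.

**Example 1.** On $\mathbb R/\mathbb Z$, let $P$ give weights $\lambda_0,\lambda_1,\lambda_2$, all close to $1/3$, to $\mathrm{vol}$, $\delta_{-1/6}$ and $\delta_{1/6}$. Then $b_P$ is the law of the weighted Fréchet mean of $(x,-\frac16,\frac16)$ with $x$ uniform.

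For $|x|\le\frac16$ this mean is near $x/3$. For $x\in(\frac16,\frac56)$ it is the weighted average of whichever lift $(x,-\frac16,\frac16)$, $(x,\frac56,\frac16)$ or $(x,\frac56,\frac76)$ has the least variance. The middle lift wins exactly when
$$\frac13+\frac{\lambda_2}{6\lambda_0}<x<\frac23-\frac{\lambda_1}{6\lambda_0}.$$
The mean is then near $\frac12$, and otherwise it lies in $[-\frac14,\frac14]$.

Take a smooth $g$ equal to $1$ near $\frac12$ and to $0$ on $[-\frac14,\frac14]$. Then $\langle g,b_P\rangle=(3\lambda_0-1)_+/(6\lambda_0)$. At equal weights, $\sqrt N\langle g,b_{P_N}-b_P\rangle$ therefore converges to the positive part of a $\mathcal N(0,\frac12)$ variable. ∎

## 5 Hypothesis Testing

We observe independent samples of sizes $N_1$ and $N_2$ from $P$ and $Q$. Let $N=N_1+N_2$ and assume $N_1/N\to\rho\in(0,1)$. Constants may now depend on $\rho$.

For a pair $\mathbf S=(S_1,S_2)$ of meta-distributions, put $\Delta(\mathbf S)=b_{S_1}-b_{S_2}$. With $\hat{\mathbf S}$ the pair of empirical measures, the test statistic is
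$$\mathbb T=\sqrt N\,\|\Delta(\hat{\mathbf S})\| .$$
A *resample* $\mathbf S^*$ of $\mathbf S$ is the pair of empirical measures of $N_1$ draws from $S_1$ and $N_2$ draws from $S_2$. Define
$$\mathsf p(\mathbf S,x)=\Pr\big\{\sqrt N\,\|\Delta(\mathbf S^*)-\Delta(\mathbf S)\|\ge x\ \big|\ \mathbf S\big\}.$$
Under $H_0$, the quantity $\mathsf p((P,Q),\mathbb T)$ is a valid $p$-value, but it is unknown. The ordinary bootstrap replaces it by $\mathsf p(\hat{\mathbf S},\mathbb T)$. Near a kink like that of Example 1, this replacement is inconsistent, because $\hat{\mathbf S}$ is displaced from $(P,Q)$ by the order of one standard error.

**Testing Procedure.** Choose a small tolerance $s>0$ and an integer $J$. Draw independent resamples $\mathbf S^1,\dots,\mathbf S^J$ of $\hat{\mathbf S}$, and report
$$\hat p=\max_{j\le J}\ \mathsf p(\mathbf S^j,\mathbb T-s).$$
Each term is a probability under a second round of resampling and can be simulated to any accuracy. Reject $H_0$ when $\hat p\le\alpha$. The procedure works because, for large $J$, some resample nearly cancels the part of the sampling error that affects the barycenters.

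**Theorem 5.1.** *Fix $\alpha\in(0,1)$ and $s>0$, and let $\kappa(P),\kappa(Q)\ge k$.*

*(i) Level. If $J\to\infty$ with $N$, however slowly, then*
$$\limsup_{N\to\infty}\ \sup_{P,Q:\ b_P=b_Q}\Pr\{\hat p\le\alpha\}\le\alpha .$$

*(ii) Exactness. Let $P,Q$ be fixed and regular with $b_P=b_Q$. Suppose that $Z=\rho^{-1/2}Z_P-(1-\rho)^{-1/2}Z_Q$, with independent summands, is not identically zero, and put $\bar F(x)=\Pr\{\|Z\|\ge x\}$. Then $\bar F(\mathbb T)$ is asymptotically uniform on $[0,1]$, and*
$$\mathsf p(\hat{\mathbf S},\mathbb T)=\bar F(\mathbb T)+o_P(1),\qquad\hat p=\bar F(\mathbb T-s)+o_P(1).$$
*The second identity holds if $J$ is fixed or grows slowly enough, depending on $P$ and $Q$. The limiting size then tends to $\alpha$ as $s\to0$.*

*(iii) Power. If $\sqrt N\,\mathcal W_1(b_P,b_Q)\ge4s$, then for all large $N$,*
$$\Pr\{\hat p>\alpha\}\le\frac{CJ}{\alpha N\,\mathcal W_1^2(b_P,b_Q)} .$$

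**Remark 5.2.** Since $J$ may grow arbitrarily slowly, the test can detect any prescribed separation of larger order than $N^{-1/2}$. For $k<1$, no test can uniformly detect separations of smaller order.

To see this, take distinct $\mu_0,\mu_1$ with $\kappa\ge k$, and let $P_t=(1-t)\delta_{\mu_0}+t\delta_{\mu_1}$. The barycenters trace a nonconstant geodesic. Dividing $[\frac14,\frac34]$ into $m$ equal parts gives neighbors $t,t'$ whose barycenters are at distance at least a constant times $1/m$. If $m/\sqrt N\to\infty$, the laws of $N$ observations from $P_t$ and from $P_{t'}$ merge in total variation.

## 6 Conclusion

Equality of Wasserstein barycenters on a closed manifold can be tested directly, without slicing, regularization or smoothness assumptions. The empirical barycenter is asymptotically Gaussian for almost every population, and the test remains valid at the others.

The results have limitations. They do not cover discrete graphs, where $F_\mu$ is piecewise linear and Proposition 3.2 fails. The test requires many barycenter computations, and we give no rule for choosing $J$ and $s$ in finite samples. We also do not know whether a limit law, possibly non-Gaussian, exists for every population of smooth positive densities.

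## References

- Agueh, M. and Carlier, G. (2011). Barycenters in the Wasserstein space. *SIAM J. Math. Anal.* 43.
- Agueh, M. and Carlier, G. (2017). Vers un théorème de la limite centrale dans l'espace de Wasserstein ? *C. R. Math.* 355.
- Andrews, D. and Shi, X. (2013). Inference based on conditional moment inequalities. *Econometrica* 81.
- Beran, R. (1988). Prepivoting test statistics: a bootstrap view of asymptotic refinements. *JASA* 83.
- Berger, R. and Boos, D. (1994). P values maximized over a confidence set for the nuisance parameter. *JASA* 89.
- Bogachev, V. (1998). *Gaussian Measures.* AMS.
- Carlier, G., Delalande, A. and Mérigot, Q. (2024). Quantitative stability of barycenters in the Wasserstein space. *Probab. Theory Relat. Fields* 188.
- Carlier, G., Delalande, A. and Mérigot, Q. (2025). Quantitative stability of the pushforward operation by an optimal transport map. *Found. Comput. Math.*
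- Carlier, G., Eichinger, K. and Kroshnin, A. (2021). Entropic-Wasserstein barycenters: PDE characterization, regularity, and CLT. *SIAM J. Math. Anal.* 53.
- Cordero-Erausquin, D., McCann, R. and Schmuckenschläger, M. (2001). A Riemannian interpolation inequality à la Borell, Brascamp and Lieb. *Invent. Math.* 146.
- Dubey, P. and Müller, H.-G. (2019). Fréchet analysis of variance for random objects. *Biometrika* 106.
- Dümbgen, L. (1993). On nondifferentiable functions and the bootstrap. *Probab. Theory Relat. Fields* 95.
- Fang, Z. and Santos, A. (2019). Inference on directionally differentiable functions. *Rev. Econ. Stud.* 86.
- Ford, W. (2026). Quantitative stability, coercivity and uniqueness of optimal transport plans. arXiv:2609.35574.
- Kim, Y.-H. and Pass, B. (2017). Wasserstein barycenters over Riemannian manifolds. *Adv. Math.* 307.
- King, A. and Rockafellar, R. T. (1993). Asymptotic theory for solutions in statistical estimation and stochastic programming. *Math. Oper. Res.* 18.
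- Kroshnin, A., Spokoiny, V. and Suvorikova, A. (2021). Statistical inference for Bures–Wasserstein barycenters. *Ann. Appl. Probab.* 31.
- Le Gouic, T. and Loubes, J.-M. (2017). Existence and consistency of Wasserstein barycenters. *Probab. Theory Relat. Fields* 168.
- Le Gouic, T., Paris, Q., Rigollet, P. and Stromme, A. (2023). Fast convergence of empirical barycenters in Alexandrov spaces and the Wasserstein space. *J. Eur. Math. Soc.* 25.
- Li, P., González-Sanz, A. and Chen, X. (2026). Central limit theorems and bootstrap for sparse regularized multimarginal optimal transport and barycenters. arXiv:2609.09538.
- Mérigot, Q. (2026). Sharp stability of Brenier maps via quantitative regularity of potentials. Preprint.
- Panaretos, V. and Zemel, Y. (2016). Amplitude and phase variation of point processes. *Ann. Statist.* 44.
- Phelps, R. (1978). Gaussian null sets and differentiability of Lipschitz map on Banach spaces. *Pacific J. Math.* 77.
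- Rustamov, R. and Majumdar, S. (2023). Intrinsic sliced Wasserstein distances for comparing collections of probability distributions on manifolds and graphs. *ICML*.
- Shalev-Shwartz, S., Shamir, O., Srebro, N. and Sridharan, K. (2010). Learnability, stability and uniform convergence. *JMLR* 11.

# Appendix

## A Proofs and additional results

### A.1 Proofs and Notes for Section 3

For $\psi\in\Psi$, set $\phi=\psi^c$ and
$$\Gamma(x,y)=c(x,y)-\phi(x)-\psi(y)\ge0,\qquad Tx=\exp_x(-\nabla\phi(x)).$$
The function $\phi$ is $D$-Lipschitz and $\Lambda$-semiconcave, so $T$ is defined almost everywhere. The function
$$M_t(x)=\sup_y\{t\,d(y,Tx)-\Gamma(x,y)\}$$
is nonnegative and nondecreasing in $t\ge0$.

**Lemma A.1.** *We have $\int M_t\,d\mathrm{vol}\le C_0t^2$ with $C_0=C_0(\mathcal X)$. If $\psi$ is a potential for $(\mu,\nu_0)$ and $\kappa(\mu)>0$, then $T\sharp\mu=\nu_0$.*

*Proof.* Let $\phi$ be differentiable at $x$. Write $y=\exp_x\xi$ with $|\xi|=d(x,y)$, and put $q=\xi+\nabla\phi(x)$. Smoothness of the exponential map gives $d(y,Tx)\le C|q|$. Semiconcavity gives
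$$c(\exp_xv,y)\le c(x,y)-\xi\cdot v+\Lambda|v|^2/2,$$
$$\varrho(x,v):=\phi(x)+\nabla\phi(x)\cdot v+\Lambda|v|^2/2-\phi(\exp_xv)\ge0 .$$
Since $\Gamma(\exp_xv,y)\ge0$, it follows that $(q\cdot v)_+\le\Gamma(x,y)+\varrho(x,v)$. Averaging over the sphere $|v|=r$ gives, for a dimensional constant $c_n>0$,
$$c_nr|q|\le\Gamma(x,y)+\bar\varrho_r(x),\qquad\int\bar\varrho_r\,d\mathrm{vol}=\Lambda r^2/2 . \tag{2}$$
The equality holds because the geodesic flow preserves Liouville measure. Taking $r=Ct/c_n$ proves the first claim.

If $\Gamma(x,y)=0$, letting $v\to0$ shows that $q=0$, so $y=Tx$. An optimal plan for $(\mu,\nu_0)$ is concentrated on $\{\Gamma=0\}$, which proves the second claim. ∎

*Proof of Proposition 3.2.* (a) Let $\pi$ be an optimal plan for $(\mu,\nu)$. The left side equals $\int\Gamma\,d\pi\ge0$. If $\kappa(\mu)>0$, then
$$t\|\nu-\nu_0\|\le t\int d(y,Tx)\,d\pi\le\int\Gamma\,d\pi+C_0t^2/\kappa(\mu).$$
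Optimizing over $t$ gives the claim with $\gamma=1/(4C_0)$.

(b) Let $\nu_*$ be a minimizer and put $\nu_0=(1-t)\nu_*+t\nu$. Apply (a) to both endpoints and integrate in $\mu$:
$$F_P(\nu_0)\le(1-t)F_P(\nu_*)+tF_P(\nu)-\gamma k\,t(1-t)\|\nu-\nu_*\|^2 .$$
Add the linear term, use the minimality of $\nu_*$, divide by $t$ and let $t\to0$.

(c) By (b) and the minimality of $b_Q$,
$$\gamma k\|b_Q-b_P\|^2\le\mathcal E_P(b_Q)\le\int[F_\mu(b_Q)-F_\mu(b_P)]\,d(P-Q)\le D\|P-Q\|_{TV}\|b_Q-b_P\|.\qquad∎$$

*Proof of Proposition 3.3.* Let $Y$ range over the probability measures on $\mathcal P(\mathcal X)\times\Psi$ with first marginal $P$. The functional
$$\mathcal J(\nu,Y)=\int\big[\langle\psi,\nu\rangle+\langle\psi^c,\mu\rangle\big]\,dY$$
is continuous and affine in each variable, on compact convex sets. Measurable selection gives $\max_Y\mathcal J(\nu,Y)=F_P(\nu)$. By the minimax theorem, some $Y$ satisfies $\mathcal J(\nu,Y)\ge F_P(b_P)$ for all $\nu$.

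Let $\psi_\mu\in\Psi$ be the conditional mean of $\psi$ given $\mu$ under this $Y$. Since $\psi\mapsto\psi^c$ is concave,
$$\langle P\psi,\nu\rangle+\int\langle\psi_\mu^c,\mu\rangle\,dP\ge F_P(b_P)\quad\text{for all }\nu .$$
At $\nu=b_P$, duality gives the reverse inequality. Hence almost every $\psi_\mu$ is a potential, and $b_P$ minimizes $\langle P\psi,\cdot\rangle$. ∎

*Proof of Proposition 3.4.* Obtain $S^{(i)}$ from $S$ by replacing $\mu_i$ with an independent copy. Then $\mathbb EF_{\mu_i}(b_{S^{(i)}})=\mathbb EF_P(b_S)$, and $\mathbb EF_S(b_S)\le F_P(b_P)$. Therefore
$$\mathbb E\,\mathcal E_P(b_S)\le D\sum_ia_i\,\mathbb E\|b_{S^{(i)}}-b_S\| .$$
When $\kappa(S)\ge k/2$, Proposition 3.2(c) bounds the norm by $Ca_i$. The complementary event has probability at most $C\epsilon^2$ by Chebyshev's inequality. This proves the first bound. The second follows from Proposition 3.2(b). ∎

### A.2 Proofs and Notes for Section 4.1

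Write $b=b_P$ and $b[G]=b_P[G]$. For a random $G\in C(\mathcal X)$, let $[G]_P$ be the least constant such that
$$\mathbb E|\langle G,\nu-b_P\rangle|\le[G]_P\,\big(\mathbb E\,\mathcal E_P(\nu)\big)^{1/2}$$
for every random $\nu\in\mathcal P(\mathcal X)$, however it is coupled with $G$. This is a seminorm. It depends only on the law of $G$, and multiplying $G$ by an indicator does not increase it.

**Lemma A.2.** *We have $[G]_P\le C(\mathbb E\operatorname{Lip}(G)^2)^{1/2}$ and*
$$\mathbb E\|b[G]-b[G']\|^2\le C\,[G-G']_P\,\big([G]_P+[G']_P\big).$$

*Proof.* The first bound follows from Proposition 3.2(b) and Cauchy–Schwarz. Minimality gives $\mathcal E_P(b[G])\le|\langle G,b[G]-b\rangle|$, so $\mathbb E\,\mathcal E_P(b[G])\le[G]_P^2$. Applying Proposition 3.2(b) to $G$ and $G'$ and adding gives
$$2\gamma k\|b[G]-b[G']\|^2\le|\langle G-G',b[G]-b\rangle|+|\langle G-G',b[G']-b\rangle| .$$
Now take expectations. ∎

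For a finite Borel partition $\mathcal A$ of $\mathcal P(\mathcal X)$, let $S^{\mathcal A}=\sum_{A\in\mathcal A}S(A)\,P(\cdot\mid A)$, ignoring null cells. The next lemma shows that the noise within the cells of a fine partition is small in this seminorm. Put $\beta=1/(16n)$.

**Lemma A.3.** *Let $R$ be a deterministic meta-distribution with $P/2\le R\le2P$, with potentials $\psi^R$ as in Proposition 3.3. Put $\xi=\psi^R-\mathbb E_P[\psi^R\mid\mathcal A]$, and suppose $P\|\xi\|_\infty\le\delta$. Then $G=\sum_ia_i\xi_{\mu_i}$ satisfies $[G]_R\le C\delta^\beta\epsilon$ in each of the following cases.*

*(a) The weights are deterministic and $\sum_ia_i^2\le\epsilon^2$.*

*(b) The weights depend on the data only through the cells containing the $\mu_i$, and $\sum_{i:\mu_i\in A}a_i^2\le\epsilon^2P(A)$ for every cell $A$.*

*Proof.* Let $m=4n$. If $X$ has mean zero on each cell, then
$$\Big\|\sum_ia_iX(\mu_i)\Big\|_{L^m}\le C\epsilon\|X\|_{L^m(P)} . \tag{3}$$
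In case (a) this is the Marcinkiewicz–Zygmund inequality. In case (b), apply that inequality conditionally on the cells and weights, and then use Jensen's inequality over the cells.

*Step 1: the slope of $G$ at a point.* Fix $y\in\operatorname{supp}b_R$ and let
$$\omega(y)=\sup_{y'\ne y}\frac{|G(y')-G(y)|}{d(y,y')} .$$
Put $r_j=2^{-j}D$. For a function $f$ and $u$ in the unit ball of $T_y\mathcal X$, write $f_{[j]}(u)=(f(\exp_yr_ju)-f(y))/r_j$. Then $\omega(y)\le2\sup_{j\ge0}\|G_{[j]}\|_\infty$.

Semiconcavity gives $\psi_{[j+1]}-\psi_{[j]}\ge-\Lambda r_j$ for every $\psi\in\Psi$. The average $w=R\psi^R$ is semiconcave and minimal at $y$, so $0\le w_{[j]}\le\Lambda r_j$. Together these bounds give
$$R\,\big|\psi^R_{[j+1]}(u)-\psi^R_{[j]}(u)\big|\le Cr_j .$$
The same estimate holds under $P\le2R$, and hence also for $\xi$.

Let $\zeta_0=\xi_{[0]}$ and $\zeta_j=\xi_{[j]}-\xi_{[j-1]}$ for $j\ge1$. Using also $P\|\xi\|_\infty\le\delta$, we obtain
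$$P|\zeta_j(u)|\le\eta_j:=C\min(r_j,\delta/r_j).$$
Each $\zeta_j$ is $C$-Lipschitz in $u$ and vanishes at $u=0$. Therefore
$$\|\zeta_j(u)-\zeta_j(u')\|_{L^m(P)}\le C\min\big(|u-u'|,\eta_j^{1/m}\big)\le C|u-u'|^{1/2}\eta_j^{1/(2m)} .$$
Since $m/2>n$, inequality (3) and Kolmogorov's continuity theorem bound the $L^m$ norm of $\sup_u|\sum_ia_i\zeta_{j,\mu_i}(u)|$ by $C\epsilon\eta_j^{1/(2m)}$. Summing over $j$ gives
$$\|\omega(y)\|_{L^4}\le\tau:=C\epsilon\delta^\beta\qquad\text{for every }y\in\operatorname{supp}b_R .$$

*Step 2: transport.* Take $\mu$ with $\kappa(\mu)>0$ for which $\psi^R_\mu$ is a potential. Define $T$, $\Gamma$ and $M_t$ from $\psi^R_\mu$, and let $H^R_\mu$ be the corresponding gap. If $\pi$ is optimal for $(\mu,\nu)$ and $t>0$, then
$$t|\langle G,\nu-b_R\rangle|\le\int t\,\omega(Tx)\,d(y,Tx)\,d\pi\le H^R_\mu(\nu)+\int M_{t\omega(Tx)}(x)\,d\mu(x).$$
For $\mu$-almost every $x$ we have $Tx\in\operatorname{supp}b_R$. Step 1 and Markov's inequality then give
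$$\mathbb EM_{t\omega(Tx)}(x)\le16\sum_{l\ge0}2^{-4l}M_{2^lt\tau}(x).$$
Multiply the transport inequality by $\kappa(\mu)\le1$, integrate against $R$ and take expectations. By Lemma A.1 and (1),
$$t\,\kappa(R)\,\mathbb E|\langle G,\nu-b_R\rangle|\le\mathbb E\,\mathcal E_R(\nu)+Ct^2\tau^2 .$$
Since $\kappa(R)\ge k/2$, optimizing over $t$ finishes the proof. ∎

The trivial partition gives $[(S-P)\psi]_P\le C\epsilon$.

Call $\mathcal A$ *$\delta$-fine* if $P\|\psi-\mathbb E_P[\psi\mid\mathcal A]\|_\infty\le\delta$. Every $P$ has a $\delta$-fine partition whose cells have mass at least some $\theta=\theta(\mathcal X,\delta)>0$. To build it, split $\Psi$ into $m$ Borel sets of diameter at most $\delta'<1$ and pull them back by $\mu\mapsto\psi_\mu$. Then merge all cells of mass below $\delta'/m$ into a largest cell. The result is $C\delta'$-fine.

**Lemma A.4.** *Let $R=(1+f)P$ with $Pf=0$ and $\|f\|_\infty\le\frac12$, and put $G=(R-P)\psi$. Then*
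$$\mathcal E_P(b_R)\le2|\langle G,b_R-b\rangle|,\qquad\|b_R-b[G]\|\le C\|f\|_\infty^{3/2}.$$

*Proof.* We have
$$F_R(\nu)-F_R(b)=\mathcal E_P(\nu)+\langle G,\nu-b\rangle+(R-P)H(\nu).$$
By (1), the last term is at most $\|f\|_\infty\mathcal E_P(\nu)$ in absolute value. Taking $\nu=b_R$ gives the first claim.

Since $\operatorname{Lip}G\le D\|f\|_\infty$, both $\mathcal E_P(b_R)$ and $\mathcal E_P(b[G])$ are at most $C\|f\|_\infty^2$. The inequality $F_R(b_R)\le F_R(b[G])$ and Proposition 3.2(b) now give $\gamma k\|b_R-b[G]\|^2\le C\|f\|_\infty^3$. ∎

*Proof of Theorem 4.1.* We argue along an arbitrary sequence of populations and weights with $\epsilon\to0$. Write $\hat b=b_S$.

*Step 1: comparison with a fixed reweighting.* Let $R=(1+\epsilon f)P$ be deterministic, with $Pf=0$ and $|f|\le K$ for a fixed $K$. We claim that
$$\tfrac12\gamma k\|\hat b-b_R\|^2\le|\langle(S-R)\psi,\hat b-b_R\rangle|+o_P(\epsilon^2). \tag{4}$$

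By Propositions 3.2 and 3.4, the quantities $\mathcal E_P(\hat b)$, $\mathcal E_P(b_R)$ and $\|\hat b-b_R\|^2$ have expectation $O(\epsilon^2)$. So does
$$\mathcal E_R(\hat b)\le\mathcal E_P(\hat b)+DK\epsilon\|\hat b-b_R\| .$$
Define
$$\ell_\mu=\langle\psi^R_\mu-\psi_\mu,\hat b-b_R\rangle=H_\mu(\hat b)-H_\mu(b_R)-H^R_\mu(\hat b).$$
The first expression gives $\sup_\mu|\ell_\mu|=O_P(\epsilon)$. The second, together with (1), gives $P|\ell|=O_P(\epsilon^2)$. Hence $P\ell^2=O_P(\epsilon^3)$.

Fix $\delta'>0$. Choose a partition $\mathcal B$ on whose cells both $\psi$ and $\psi^R$ oscillate by at most $\delta'$. Its size can be bounded in terms of $\mathcal X$ and $\delta'$. Decompose
$$(S-R)\ell=(S-S^{\mathcal B})\ell+(S^{\mathcal B}-P)\ell+(P-R)\ell .$$

- Lemma A.3, applied to $R$ and to $P$, bounds the expected absolute value of the first term by $(\delta')^\beta O(\epsilon^2)$. The implied constant does not depend on $\delta'$.
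- We have $\mathbb E\|dS^{\mathcal B}/dP-1\|_{L^2(P)}^2\le|\mathcal B|\epsilon^2$. By Cauchy–Schwarz, the second term is $O_P(\epsilon^{5/2})$.
- The third term is at most $K\epsilon P|\ell|=O_P(\epsilon^3)$ in absolute value.

Since $\delta'$ is arbitrary, $(S-R)\ell=o_P(\epsilon^2)$.

Proposition 3.3 gives $\langle R\psi^R,\hat b-b_R\rangle\ge0$. Together with Proposition 3.2(a), this yields
$$0\ge F_S(\hat b)-F_S(b_R)\ge\langle(S-R)\psi^R,\hat b-b_R\rangle+\gamma\kappa(S)\|\hat b-b_R\|^2 .$$
Replacing $\psi^R$ by $\psi$ changes the right side by $(S-R)\ell$. Also $\kappa(S)\ge k/2$ with probability tending to one. This proves (4).

*Step 2: choosing the reweighting from the data.* Fix $\delta\in(0,1)$ and a $\delta$-fine partition $\mathcal A$ with cell masses at least $\theta$. Write $S^{\mathcal A}=(1+\epsilon\hat f)P$. Then $\mathbb E\|\hat f\|_\infty^2\le\theta^{-2}$, so for a fixed large $K$ the event $\Omega=\{\|\hat f\|_\infty\le K\}$ has probability at least $1-\delta$.

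Take a $\delta^\beta$-net, in the supremum norm, of the centered $\mathcal A$-measurable functions bounded by $K$. Its size is bounded along the sequence. On $\Omega$, let $f$ be a net point nearest to $\hat f$. Off $\Omega$, let $f=0$. Put $R=(1+\epsilon f)P$. By a union bound over the net, (4) holds for this random $R$.

Let $G=1_\Omega(S-P)\psi$ and $G'=(R-P)\psi$. Then
$$G-G'=1_\Omega(S-S^{\mathcal A})\psi+1_\Omega(S^{\mathcal A}-R)\psi .$$
The second summand is $D\delta^\beta\epsilon$-Lipschitz. Lemmas A.2 and A.3 therefore give
$$[G-G']_P\le C\delta^\beta\epsilon,\qquad[G]_P+[G']_P\le C\epsilon .$$
By Lemma A.4, $\mathbb E\,\mathcal E_P(b_R)\le4[G']_P^2\le C\epsilon^2$ once $K\epsilon\le\frac12$. It follows that
$$\mathbb E|\langle G-G',\hat b-b_R\rangle|\le C\delta^\beta\epsilon^2,\qquad\mathbb E\|b[G]-b[G']\|^2\le C\delta^\beta\epsilon^2 .$$
On $\Omega$, the first bound controls the right side of (4). Lemma A.4 also gives $\|b_R-b[G']\|=o(\epsilon)$. Hence
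$$\limsup\Pr\big\{\|\hat b-b[(S-P)\psi]\|>\eta\epsilon\big\}\le\delta+C\delta^\beta/\eta^2 .$$
Let $\delta\to0$. ∎

### A.3 Proofs and Notes for Section 4.2

Lipschitz curves in $\mathcal F$ need not be differentiable in norm anywhere, as a moving point mass shows. The next lemma excludes this behavior for curves of barycenters. We identify $\mathcal F$ isometrically with a space of functionals on $C^1(\mathcal X)$.

We use two known facts.

- If $\kappa(P)>0$, then $b_P$ is absolutely continuous (Kim and Pass, 2017).
- If $u$ is the gradient of a convex function, its oscillation on a ball $B_t(x)$ is at most $Ct^{1-n}|Du|(B_{2t}(x))$ (see Ford, 2026, Section 2). By Fubini's theorem, the integral of this oscillation over a compact set is $O(t)$.

**Lemma A.5.** *Suppose that $\epsilon_j\downarrow0$, that $\mathcal E_P(\nu_j)=O(\epsilon_j^2)$, and that $\langle g,\nu_j-b\rangle/\epsilon_j\to\langle g,h\rangle$ for every $g\in C^1(\mathcal X)$. Then $h\in\mathcal F$.*

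*Proof.* By (1) and Fatou's lemma, we can choose a measure $\mu$ with $\kappa(\mu)>0$ and potential $\psi_\mu$, and a subsequence, such that optimal plans $\pi_j$ for $(\mu,\nu_j)$ satisfy $\int\Gamma\,d\pi_j\le C\epsilon_j^2$. In this proof, $C$ may depend on $\mu$ and on the sequence. Only constants written $C_g$ depend on the test function.

Split $\mathcal X$ into finitely many Borel pieces, each compactly contained in a coordinate ball. In these coordinates, write $u=-\partial\phi$, and let $\operatorname{Exp}(x,\xi)$ be the exponential of the covector $\xi$. Thus $Tx=\operatorname{Exp}(x,u(x))$ and $y=\operatorname{Exp}(x,u(x)+q)$, with $q$ as in Lemma A.1.

By semiconcavity, $u$ has bounded variation. The argument of Lemma A.1, carried out in coordinates, gives
$$q\cdot v\le\Gamma(x,y)+(u(x+v)-u(x))\cdot v+C|v|^2 \tag{5}$$
whenever $v$ is small and $\phi$ is differentiable at $x$ and $x+v$. The oscillation $O_t(x)$ of $u$ on $B_t(x)$ satisfies $\int O_t\,d\mu\le Ct$. Also, (2) with $r=\epsilon_j$ gives $\int|q|\,d\pi_j\le C\epsilon_j$.

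Fix a smooth $g$ with $\operatorname{Lip}g\le1$. We estimate
$$\langle g,\nu_j-b\rangle=\int\big(g(y)-g(Tx)\big)\,d\pi_j$$
by splitting the integral at $|q|=r$.

*Long displacements.* Pass to a subsequence, independent of $g$, along which the images of $\epsilon_j^{-1}|q|\pi_j$ under $|q|$ converge weakly to a finite measure $\sigma$. After division by $\epsilon_j$, the contribution of $\{|q|\ge r\}$ has upper limit at most $\chi(\|g\|_\infty)$, where
$$\chi(a)=\int_{(0,\infty)}\min(C,2a/z)\,d\sigma(z).$$
By dominated convergence, $\chi(a)\to0$ as $a\to0$.

*Short displacements.* Let $e(x)=\partial_\xi(g\circ\operatorname{Exp})(x,u(x))$, so that $|e|\le C|\nabla g(Tx)|\le C$. Fix $\eta\in(0,1)$ and a finite $\eta$-net $V$ of the ball of radius $C$. Let $v=v(x)\in V$ be nearest to $e(x)$. On $\{|q|<r\}$,
$$g(y)-g(Tx)\le v\cdot q+(\eta+C_gr)|q| .$$
Fix $K\ge1$, put $t=K\epsilon_j$, and write $\Delta_vf=f(x+tv)-f(x)$. There are two cases.

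If $|\Delta_vu|>\sqrt r$, then $v\cdot q\le Cr\le C\sqrt r\,O_{Ct}$.

If $|\Delta_vu|\le\sqrt r$, then (5) and a Taylor expansion of $g\circ\operatorname{Exp}$ give
$$v\cdot q\le\Gamma/t+v\cdot\Delta_vu+Ct\big(|\nabla g(Tx)|+\eta\big),$$
$$v\cdot\Delta_vu\le|\Delta_v(g\circ T)|+Ct|\nabla g(Tx)|+(\eta+C_g\sqrt r)\,O_{Ct}+C_gt^2 .$$

Let $\mathrm{TV}(g\circ T)$ be the total variation of $g\circ T$, summed over the coordinate balls. Then $\int|\Delta_v(g\circ T)|\,d\mu\le Ct\,\mathrm{TV}(g\circ T)$ for each fixed $v\in V$. Integrate the preceding bounds, divide by $\epsilon_j$, and let $j\to\infty$ and then $r\to0$. This gives
$$\langle g,h\rangle\le\chi(\|g\|_\infty)+\frac CK+CK\Big(\eta+\int|\nabla g|\,db+|V|\,\mathrm{TV}(g\circ T)\Big). \tag{6}$$

*Conclusion.* Suppose there are smooth $1$-Lipschitz functions $g_m\to0$ uniformly with $\langle g_m,h\rangle\ge a>0$. Then $\nabla g_m\to0$ weakly in $L^2(\mathrm{vol})$.

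Each $g_m\circ T$ is a $C$-Lipschitz function of $(x,u(x))$. Its distributional derivative therefore has a uniformly bounded density with respect to $dx+|Du|$. These densities tend weakly to zero in $L^2(dx+|Du|)$, because $g_m\circ T\to0$ uniformly.

By Mazur's lemma, we may pass to convex combinations of tails of the sequence for which all these convergences are strong. Then $\mathrm{TV}(g_m\circ T)\to0$. Since $b$ is absolutely continuous and the gradients are bounded, also $\int|\nabla g_m|\,db\to0$. Now (6) gives $a\le C/K+CK\eta$ for all $K$ and $\eta$, a contradiction.

Consequently, for each $a>0$ there is $C_a$ such that $|\langle g,h\rangle|\le a\operatorname{Lip}g+C_a\|g\|_\infty$. By the Hahn–Banach theorem, $h$ is the sum of a finite signed measure and a functional bounded by $a\operatorname{Lip}g$. The measure has total mass zero, since both $h$ and that functional vanish on constants. As $a$ is arbitrary, $h\in\mathcal F$. ∎

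*Proof of Theorem 4.3.* By Proposition 3.2(c), the map $\Phi(f)=b_{P^f}-b_P$ is locally Lipschitz from $C(\mathcal P(\mathcal X))$ to $\mathcal F$. Fix a countable dense set $\mathcal G\subset C^1(\mathcal X)$.

Consider first a line $t\mapsto\Phi(f_0+tf)$. For almost every $t$, its pairings with all $g\in\mathcal G$ are differentiable. The Lipschitz bound extends this to all $g\in C^1(\mathcal X)$, which defines a weak derivative $h_t$. Proposition 3.2(c) and Lemma A.5, applied at $P^{f_0+tf}$, show that $h_t\in\mathcal F$.

The map $t\mapsto h_t$ is locally bounded. It is strongly measurable because $\mathcal F$ is separable and $\mathcal G$ determines its norm. Testing against $\mathcal G$ shows that the curve is an indefinite Bochner integral of $h_t$. Hence the curve is differentiable in norm for almost every $t$.

Next choose a sequence $(f_j)$ in the Cameron–Martin space of $\Pi$ that is dense in $C(\mathcal P(\mathcal X))$. The conditional laws of $\Pi$ on lines parallel to $f_j$ are absolutely continuous. So at $\Pi$-almost every point, $\Phi$ has a norm derivative in every direction $f_j$. By the Lipschitz bound and completeness, it then has one in every direction.

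A locally Lipschitz real function on a separable Banach space is Gateaux differentiable almost everywhere for every Gaussian measure of full support (Phelps, 1978). Applying this to each $\langle g,\Phi\rangle$ with $g\in\mathcal G$ shows that the directional derivative of $\Phi$ is almost surely linear in the direction.

Let $f_0$ be such a point, with derivative $L$, and put $P'=P^{f_0}$. In total variation,
$$P^{f_0+tf}=\big(1+t(f-P'f)\big)P'+O(t^2).$$
Proposition 3.2(c) bounds $\|Lf\|$ by a constant times $\|f-P'f\|_{L^1(P')}$. Continuous functions are dense in $L^1(P')$, so $L$ extends to that space. The same Lipschitz bound extends the expansion in Definition 4.2 to all bounded Borel $f$. ∎

*Proof of Theorem 4.4.* Choose increasing finite partitions $\mathcal A_m$ that generate the Borel sets modulo null sets. By martingale convergence they are $\delta_m$-fine, with $\delta_m\to0$.

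Let $S$ be a weighted empirical measure with weights independent of the data and $\mathbb E\epsilon^2=O(1/N)$. Lemmas A.2 and A.3 give
$$N\,\mathbb E\big\|b[(S-P)\psi]-b[(S^{\mathcal A_m}-P)\psi]\big\|^2=O(\delta_m^\beta),$$
with a constant independent of $m$. On the finite-dimensional space of centered $\mathcal A_m$-measurable functions, $f\mapsto b_{(1+f)P}$ is Lipschitz near zero and Gateaux differentiable there. It is therefore Fréchet differentiable at zero. Theorem 4.1 and Lemma A.4 now yield
$$\sqrt N(b_S-b)=\sqrt N\,L\Big(\frac{dS^{\mathcal A_m}}{dP}\Big)+r_{m,N},\qquad\lim_m\limsup_N\Pr\{\|r_{m,N}\|>\eta\}=0 \tag{7}$$
for every $\eta>0$.

Take $S=P_N$. By the multinomial central limit theorem, the leading term converges to a centered Gaussian vector $Z_m$. By (7), the laws of $\sqrt N(b_{P_N}-b)$ form a Cauchy sequence in the Prokhorov metric, which is complete. Their limit is also the limit of the laws of $Z_m$, so it is centered Gaussian.

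Finally, the pairing of the leading term with $g$ is $N^{-1/2}\sum_i\mathbb E_P[I_g\mid\mathcal A_m](\mu_i)$. Since $\mathbb E_P[I_g\mid\mathcal A_m]\to I_g$ in $L^2(P)$, the expansion follows. The bound on $I_g$ comes from Proposition 3.2(c). ∎

### A.4 Proofs and Notes for Section 5

Resampling can be carried out on indices. First- and second-round resamples are then weighted empirical measures of the original data, with weights independent of the data.

For the first group, elementary multinomial estimates give $N_1\mathbb E\sum_ia_i^2\le3$ and $\sqrt N\max_ia_i\to0$ in probability. They also show that $N_1\sum_ia_i^2$ tends in probability to $2$ in the first round and to $3$ in the second. If all cells of a partition have mass at least $\theta$, Chebyshev's inequality then shows that, with probability tending to one,
$$\sum_{i:\mu_i\in A}a_i^2\le4P(A)/N_1\qquad\text{for every cell }A. \tag{8}$$
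The same statements hold for the second group.

*Proof of Theorem 5.1(i).* Take a sequence of null pairs along which the upper limit is attained. Fix $\delta\in(0,1)$, and choose $\delta$-fine partitions for $P$ and $Q$ with cell masses at least $\theta$. Along a subsequence, the numbers of cells are constant and their masses converge.

For a pair $\mathbf S$, let $z(\mathbf S)$ be the vector with entries $\sqrt N(S_1(A)-P(A))$ and $\sqrt N(S_2(A')-Q(A'))$, where $A$ and $A'$ run over the cells of the two partitions.

*Step 1: finding a good resample.* By the multinomial central limit theorem, $z(\hat{\mathbf S})$ and the increments $z(\mathbf S^j)-z(\hat{\mathbf S})$ converge jointly to independent copies $\zeta_0,\zeta_1,\dots$ of one centered Gaussian vector. Its support is a linear space, so $\inf_{j\ge1}|\zeta_0+\zeta_j|_1=0$ almost surely.

We can therefore fix $J_0$ so that, for large $N$, with probability at least $1-\delta$, some $j\le J_0$ satisfies
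$$|z(\mathbf S^j)|_1<\delta^\beta .$$
Eventually $J\ge J_0$. Let $\mathbf S$ be the first such resample, and let $\mathbf S^*$ be a resample of it. Let $\Omega$ be the event that $\mathbf S$ exists and that (8) holds for both groups of $\mathbf S$ and of $\mathbf S^*$. For large $N$, we have $\Pr(\Omega)\ge1-2\delta$.

*Step 2: comparing its resampling law with the null law.* Couple the cell of each draw from $\mathbf S$ maximally with a cell drawn from the corresponding population. The new cells produce a vector $\tilde z$ that has the law of $z(\hat{\mathbf S})$ and is independent of $\mathbf S$. Each coupling fails with probability $O(N^{-1/2})$. Computing the variance of the centered sum gives
$$\mathbb E\big[1_\Omega\,|z(\mathbf S^*)-z(\mathbf S)-\tilde z|_1^2\big]\to0 .$$

For the first group, with partition $\mathcal A$, define
$$\bar G(z)=N^{-1/2}\sum_Az_A\,\mathbb E_P[\psi\mid A].$$
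Define $\bar G'$ in the same way for the second group. Then $\operatorname{Lip}\bar G(z)\le DN^{-1/2}|z|_1$, and
$$(S_1-P)\psi=\bar G(z(\mathbf S))+(S_1-S_1^{\mathcal A})\psi .$$

The choice of $\mathbf S$ and the event $\Omega$ depend on the data only through the cells. So Lemma A.3(b) applies to the weights multiplied by $1_\Omega$. Together with Lemmas A.2 and A.3(a), it shows that for large $N$ each of
$$\big[1_\Omega(S_1-P)\psi\big]_P,\qquad\big[1_\Omega\big((S_1^*-P)\psi-\bar G(\tilde z)\big)\big]_P,\qquad\big[(\hat S_1-P)\psi-\bar G(z(\hat{\mathbf S}))\big]_P$$
is at most $C\delta^\beta N^{-1/2}$. In particular,
$$[\bar G(\tilde z)]_P=[\bar G(z(\hat{\mathbf S}))]_P\le CN^{-1/2}.$$
The same bounds hold for $Q$.

Put $\Theta(z)=\sqrt N\,\|b_P[\bar G(z)]-b_Q[\bar G'(z)]\|$. Apply Theorem 4.1 to $\hat{\mathbf S}$, to the finitely many $\mathbf S^j$ with $j\le J_0$, and to their resamples. With Lemma A.2 and $b_P=b_Q$, this gives
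$$\mathbb T=\Theta(z(\hat{\mathbf S}))+r+o_P(1),$$
$$\sqrt N\,\|\Delta(\mathbf S^*)-\Delta(\mathbf S)\|=\Theta(\tilde z)+r'+o_P(1)\quad\text{on }\Omega,$$
where $\mathbb Er^2+\mathbb E(r')^2\le C\delta^\beta$. The constant $C$ does not depend on $\delta$ or $J_0$.

*Step 3: the level.* Fix $\eta\in(0,s)$ and take $\delta$ small. The variable $\Theta(\tilde z)$ is independent of $\mathbf S$ and has the law of $\Theta(z(\hat{\mathbf S}))$. By Markov's inequality, for large $N$, with probability at least $1-\eta$, the resampling law at $\mathbf S$ is within Prokhorov distance $\eta$ of the law of $\mathbb T$. On this event,
$$\hat p\ge\mathsf p(\mathbf S,\mathbb T-s)\ge\mathsf p((P,Q),\mathbb T)-\eta .$$
Since $\mathsf p((P,Q),\mathbb T)$ is a valid $p$-value, $\Pr\{\hat p\le\alpha\}\le\alpha+2\eta$. Let $\eta\to0$. ∎

*Proof of Theorem 5.1(ii).* Theorem 4.4 gives $\mathbb T\rightsquigarrow\|Z\|$. Let $\mathbf S$ be $\hat{\mathbf S}$ or a fixed $\mathbf S^j$. Apply (7) to both groups of $\mathbf S$ and of $\mathbf S^*$, and subtract.

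Conditionally on $\mathbf S$, the multinomial central limit theorem applies to the leading term, with the same limit as for a sample from $(P,Q)$. Letting $m\to\infty$ shows that the conditional law of $\sqrt N(\Delta(\mathbf S^*)-\Delta(\mathbf S))$ converges in probability to the law of $Z$.

The norm of a nonzero centered Gaussian vector in a separable Banach space has a continuous distribution function (Bogachev, 1998, Section 4.4). Hence $\bar F(\mathbb T)$ is asymptotically uniform, and
$$\sup_x|\mathsf p(\mathbf S,x)-\bar F(x)|\to0\quad\text{in probability}.$$
This proves both identities for fixed $J$. A diagonal argument allows $J$ to grow slowly. ∎

*Proof of Theorem 5.1(iii).* Put $x=\sqrt N\,\|b_P-b_Q\|\ge4s$. Proposition 3.4 and Markov's inequality give
$$\Pr\{\mathbb T<3x/4\}\le C/x^2,\qquad\mathbb E\,\mathsf p(\mathbf S^j,x/2)\le C/x^2 .$$
When $\mathbb T\ge3x/4$, we have $\mathbb T-s\ge x/2$. Markov's inequality and a union bound over $j\le J$ then give $\Pr\{\hat p>\alpha\}\le CJ/(\alpha x^2)$. ∎
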